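# The isotopy problem for Heegaard splittings is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed, orientable, irreducible 3-manifold in which no algorithm decides whether two minimal genus Heegaard surfaces are isotopic. The classification problem for Heegaard splittings therefore has no algorithmic solution in general. We also obtain a virtually free group in which Nielsen equivalence of generating tuples is undecidable.

## 1. Introduction

The classification problem for Heegaard splittings asks, for each closed 3-manifold, for a complete list without duplication of its irreducible splittings up to isotopy [CG, CGK1]. It goes back to a question in Alexander's 1932 ICM address (see [CGK2]).

The best known results are positive.

- Johannson [Jh] proved finiteness theorems for splittings of bounded genus in Haken manifolds, modulo twists along tori.
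- Lackenby [La] and Li [Li] gave algorithms that list the splittings of bounded genus, possibly with duplications, in simple manifolds with boundary and in closed atoroidal manifolds respectively.
- Johnson [Jo] removed the duplications for manifolds with a partially flat angled ideal triangulation.
- Colding, Gabai and Ketover [CG, CGK1] solved the problem for closed non-Haken hyperbolic manifolds.

Twists along tori can produce infinitely many isotopy classes [BD], and computing Heegaard genus is NP-hard [BDS]. To my knowledge, no undecidability result was known for the isotopy problem.

Surfaces are given to algorithms as subcomplexes of subdivisions of a fixed triangulation. Our results hold whether or not isotopies are required to preserve sides.

**Theorem A.** *There is a closed, orientable, irreducible 3-manifold $M$ in which no algorithm decides whether two Heegaard surfaces are isotopic. This remains true if both have minimal genus and a homeomorphism of $M$ carries one to the other. No algorithm enumerates the irreducible Heegaard splittings of $M$ up to isotopy without duplication.*

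This follows from a realization theorem. Let $F$ be the free group of rank two.

**Theorem B.** *For every finitely generated subgroup $H\le F\times F$ there are a closed, orientable, irreducible 3-manifold $M$ and a computable family $(\Sigma_\gamma)_{\gamma\in F\times F}$ of pairwise homeomorphic, minimal genus Heegaard splittings of $M$ such that $\Sigma_\gamma$ is isotopic to $\Sigma_{\gamma'}$ if and only if $\gamma H=\gamma'H$.*

Nielsen equivalence is known to be undecidable in some small cancellation groups, by the Rips construction (see [KW]). Our proof gives the following.

**Theorem C.** *There is a finitely generated virtually free group in which Nielsen equivalence of generating tuples of minimal size is undecidable.*

Our manifolds are toroidal. We make no claim about closed Haken hyperbolic manifolds.

### Method

Bachman [B1, B2] showed that a sufficiently complicated gluing surface is a *barrier*: it persists through a whole sequence of generalized Heegaard splittings, so an amalgamated splitting remembers its factors. This reduces Theorem B to the following statement.

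**Proposition 1.1.** *Given $H$, there are*

- *a compact, orientable, irreducible manifold $M_0$ with connected incompressible boundary, which is not an $I$-bundle,*
- *an epimorphism from $\pi_1M_0$ to a virtually free group $G$, and*
- *a computable family of Heegaard splittings of $M_0$, with handlebodies $V_\gamma$ of genus $n=\dim H_1(G;\mathbb F_2)$,*

*such that the following are equivalent:*

1. *$\gamma H=\gamma'H$;*
2. *the splittings $V_\gamma$ and $V_{\gamma'}$ are isotopic;*
3. *bases of $\pi_1V_\gamma$ and $\pi_1V_{\gamma'}$ map to Nielsen equivalent tuples in $G$.*

*The splittings differ by homeomorphisms of $M_0$ that fix its boundary.*

The manifold $M_0$ is a machine. Two "tokens" travel in two Seifert pieces. A token can move only through an open "door", and a circuit forces the two tokens to follow a generator of $H$ together.

The implication (2)⇒(3) is the classical Nielsen invariant of a splitting (see [LM]). We prove (1)⇒(2) in §4. We prove (3)⇒(1) in §§5–8 by folding trees [St, BF], a method applied to Nielsen equivalence in [KW, Lo]. The central step, Lemma 6.1, is an algebraic analogue of Bachman's barrier argument: every folding sequence must cross a certain edge, and what it records just before crossing is an invariant.

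All homology has coefficients in $\mathbb F_2$, and a *character* is a homomorphism to $\mathbb F_2$.

## 2. The group

### The control graph

Let $\Gamma$ be two 4-cycles joined at a vertex $w_0$. It is bipartite, with 7 vertices and 8 edges. Identify $F=\pi_1(\Gamma,w_0)$. Let $\tilde\Gamma$ be the universal cover, with base vertex $x_0$.

Choose a finite connected simplicial graph $K$ with base vertex $c_0$, and a map $p=(p_1,p_2):K\to\Gamma\times\Gamma$, as follows.

- We have $p(c_0)=(w_0,w_0)$ and $p_*\pi_1K=H$.
- Along each edge of $K$, one coordinate $p_k$ crosses an edge $e$ of $\Gamma$ and the other stays at a vertex. We call $(k,e)$ the *label* of the edge.
- Every label occurs.

A wedge of cycles spelling generators of $H$, with some paths attached, will do. The parity of $p(c)$ divides the vertices of $K$ into two classes $I\ni c_0$ and $J$, each with at least two elements.

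Let $\hat K$ be the cover of $K$ whose vertices are the pairs $(c,x)$ with $x\in\tilde\Gamma\times\tilde\Gamma$ lying over $p(c)$. Write $\gamma x_0=(\gamma_1x_0,\gamma_2x_0)$. Then

$$(c_0,\gamma x_0)\text{ and }(c_0,\gamma'x_0)\text{ lie in the same component of }\hat K\iff\gamma H=\gamma'H.\tag{2.1}$$

### A finite group

Let $D_4=\langle a,\rho\mid a^2,\rho^4,(a\rho)^2\rangle$ and $a_i=\rho^ia$. Put
$$\Theta=D_4\rtimes\langle t\mid t^{16}\rangle,\qquad ta_it^{-1}=a_{i+1},\qquad z=\rho^2t^8 .$$
The 2-group $\Theta$ is generated by $a$ and $t$. Its characters are spanned by the $a$-exponent and the $t$-exponent. Its Frattini subgroup is $\langle\rho,t^2\rangle$. The conjugates of $a$ are the $a_i$, and $z$ is a central involution outside $D_4$.

**Lemma 2.1.**

(a) *If $g\notin\langle\rho,t^2\rangle$, then $z\notin\langle g\rangle$.*

(b) *The Whitehead link group maps onto $\Theta$ so that the meridian and longitude of the first component map to $a$ and $1$, and some simple closed curve on the second boundary torus maps to $z$.*

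*Proof.* (a) Write $g=dt^j$ with $d\in D_4$. If $j$ is odd, then $g^8=t^8$. If $j$ is even, then $d$ is a reflection and $g^2=\rho^jt^{2j}$. In all cases the involution in $\langle g\rangle$ is $t^8$ or $g$.

(b) The standard two-bridge presentation is $\langle a,t\mid aw=wa\rangle$, with $w=tat^{-1}a^{-1}t^{-1}at$. The longitudes are $l_1=wa^{-1}$ and $l_2=w't^{-1}$, where $w'$ is $w$ with $a$ and $t$ exchanged. In $\Theta$ we have $w=a_1a_0a_{-1}=a$ and $l_2=(a_0a_1)^2=\rho^2$. Take the curve $l_2t^8$. ∎

### The circuit

Let $k$ range over $\{1,2\}$, $w$ and $e$ over the vertices and edges of $\Gamma$, and $c$ over the vertices of $K$. The *signals* are the symbols
$$[c],\quad \sigma_{k,w},\quad \alpha_{k,e},\quad \kappa_{k,e},\quad r_k,\quad \alpha,\quad u .$$
The *rules*, each with premises and a conclusion, are:

- (R1) $[c]\Rightarrow\sigma_{k,p_k(c)}$, for all $c,k$.
- (R2) $[c]\wedge[c']\Rightarrow\sigma_{k,w}$, for every edge $cc'$ and all $k,w$.
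- (R3) $\bigwedge_{k,e}\alpha_{k,e}\Rightarrow\alpha$.
- (R4) $\alpha\wedge[c]\wedge[c']\Rightarrow\kappa_{k,e}$, for every edge $cc'$ with label $(k,e)$.
- (R5) $r_1\wedge r_2\Rightarrow u$.
- (R6) The conjunction of all signals $\Rightarrow\sigma_{1,w_0}$.

Rule (R6) serves only to make $\partial M_0$ connected.

We define a graph of groups $\mathbb A$ with all edge groups of order two. An edge is attached by naming an involution. The vertices are as follows.

- Each **signal** has group $\mathbb Z/2$.
- Each rule with $m$ premises has a **gate** with group $(\mathbb Z/2)^m$. Edges from the premises are attached at the basis elements. The product of the basis is the gate's *output*.
- The set $I=\{c_1,\dots,c_r\}$ has a **switch** with group $(\mathbb Z/2)^r$ and basis $c_1,\dots,c_r$. For each $i<r$ an edge from $u$ is attached at $c_ic_{i+1}$. The set $J$ has a similar switch.
- There are two **cores** $C_k=F\times\langle h\mid h^2\rangle$.
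- Each $(k,e)$ has a **door** with group $\langle h,\kappa\mid h^2,\kappa^2,(h\kappa)^4\rangle$. An edge from $h\in C_k$ is attached at $h$, and an edge from $\kappa_{k,e}$ at $\kappa$. Put $h'=\kappa h\kappa$.
- A **diode** has group $\Theta$, an input edge attached at $a$, and an output edge attached at $z$. There is one diode
  - from the output of each gate to the conclusion of its rule,
  - from each basis element $c$ of a switch to $[c]$,
  - from each $\sigma_{k,w}$ to $h\in C_k$ (the **sources**),
  - from $h\in C_k$ to $r_k$ (the **tokens**), and
  - from $hh'$ in the door $(k,e)$ to $\alpha_{k,e}$.

Diodes of the last two kinds are called **sensors**. A diode ending at a signal *feeds* that signal.

Let $\mathbb A^\circ$ be the subgraph obtained by deleting the diodes. It is connected because of (R6). Its edges at doors form a forest. Extend this forest to a spanning tree of $\mathbb A^\circ$, and **double** every other edge of $\mathbb A^\circ$. This completes the definition of $\mathbb A$.

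The group $G=\pi_1\mathbb A$ is virtually free, since its vertex groups are virtually free and its edge groups are finite. A basis of $H_1(G)$ consists of $b_1(\mathbb A)$ stable letters, the element $t$ of each diode, one class for each switch, and two classes for each core.

Call an element *null* if its class in $H_1(G)$ is zero. All edge involutions are null, except those on edges from a switch to a diode. The basis elements of a given switch are homologous to each other.

## 3. The manifold

To each vertex of $\mathbb A$ we assign a *piece*, with disjoint gluing annuli for the incident edges.

- A signal is a solid torus with parallel longitudinal annuli.
- A gate is $P\times[0,1]$, where $P$ is a sphere with $m+1$ holes. The annuli are $\partial P\times[0,1]$.
- A switch is $P\times[0,1]$, where $P$ is a chain of annuli $A_{c_1},\dots,A_{c_r}$, consecutive ones being joined by a pair of pants. The annulus for $c$ is $A_c\times\{1\}$. The third boundary curve of each pair of pants, times $[0,1]$, is an annulus for $u$.
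- A door is $Y\times[0,1]$, where $Y$ is a one-holed torus containing curves $h$ and $\kappa$ that meet once. The annuli are a neighbourhood of $h$ in $Y\times\{1\}$, a neighbourhood $B\times\{0\}$ of $\kappa$ in $Y\times\{0\}$, and $\partial Y\times[0,1]$.
- A diode is the Whitehead link exterior, with annuli around the curves that map to $a$ and $z$ in Lemma 2.1.
- For a core, thicken $\Gamma$ to a one-holed torus $R$ made of vertex discs and bands. Mark an interval of $\partial R$ on each vertex disc and on one side of each band. Let $\Delta$ be a small disc inside the vertex disc $w_0$. The piece is $(R-\operatorname{int}\Delta)\times S^1$. The marked intervals, times $S^1$, are the annuli for the sources and doors.

There is one exception. The token is glued to the core along its whole first boundary torus, with meridian glued to the fibre and longitude to $\partial\Delta$.

A doubled edge uses two adjacent parallel annuli on each side, glued crosswise. Explicitly, take coordinates $S^1\times[0,5]$ on both sides for which the identity map reverses boundary orientation. Then glue $S^1\times[1,2]$ on each side to $S^1\times[3,4]$ on the other, by translation.

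Let $M_0$ be the resulting orientable manifold. The fundamental group of each piece maps onto its vertex group in the evident way; for a core we kill $\partial\Delta$ and the square of the fibre. These maps combine to an epimorphism $\pi_1M_0\to G$. The corresponding cover of $M_0$ is a tree of spaces over the Bass–Serre tree $T$ of $\mathbb A$.

**Lemma 3.1.** *The manifold $M_0$ is irreducible, has connected incompressible boundary, and is not an $I$-bundle.*

*Proof.* Regard each core together with its token as one piece. All pieces are irreducible and all gluing annuli are incompressible, so $M_0$ is irreducible.

Cores and diodes have incompressible boundary. In every other piece, an essential disc crosses the gluing annuli at least twice. This is clear for signals. For a product piece, the curves $\partial P\times\{1/2\}$ (or $\partial Y\times\{1/2\}$) are parallel to gluing annuli and separate the boundary into two $\pi_1$-injective halves. An innermost circle and outermost arc argument now shows that $\partial M_0$ is incompressible.

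For connectedness, first glue along the spanning tree of $\mathbb A^\circ$, one piece at a time, ignoring the tori $\partial\Delta\times S^1$. Each annulus used is nonseparating in the boundary of the new piece, so the boundary stays connected. A crosswise gluing replaces an annulus of the boundary by another annulus on each side. Gluing on an annulus in a boundary torus of a diode also replaces an annulus by an annulus. So $\partial M_0$ is connected.

Finally, $\pi_1M_0$ contains $F\times\mathbb Z$, so it is not a surface group. ∎

## 4. The splittings and their isotopies

We describe a splitting by *tunnels*: disjoint properly embedded arcs whose exterior $V$ is a handlebody. The Heegaard surface is $\partial V$ pushed into the interior.

### Arc systems

The standard arc system in $R-\operatorname{int}\Delta$ consists of the following arcs.

- For each band $e$, a cocore $\beta_e$ from the middle of the marked interval to the unmarked side.
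- An arc $\omega$ in the vertex disc $w_0$, from $\partial\Delta$ to an unmarked point of $\partial R$.

The $\beta_e$ cut $R$ into *regions*, each containing one source interval. We allow two moves.

**(a)** Slide the outer end of $\omega$ around the boundary of its region, without crossing the source interval, to another unmarked point of $\partial R$.

**(b)** If $\omega$ ends next to the unmarked end of $\beta_e$, slide that end of $\beta_e$ over $\Delta\cup\omega$.

In $R$ itself the arcs $\beta_e$ change only by isotopy. So the lifted regions in $\tilde R$ remain labelled, through their source intervals, by the vertices of $\tilde\Gamma$. Fix the lift $\tilde\Delta$ of $\Delta$ in the vertex disc $x_0$. The *position* of an arc system is the label of the region containing $\tilde\Delta$. Move (b) changes the position across a lift of $e$, and a move (a) can prepare this for any adjacent edge.

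Working outward from $x_0$ in the tree $\tilde\Gamma$, choose in this way an arc system of position $x$ for every vertex $x$. This is algorithmic. When $x$ lies over $w_0$, we finish by returning all endpoints to their standard places. Such a system cuts $R-\operatorname{int}\Delta$ into discs with the standard boundary pattern. It is therefore the image of the standard system under a homeomorphism fixing the boundary.

### Tunnels and blocks

A *wiring* chooses one feeding diode for each signal, never the diode of (R6). Given a wiring and an arc system in each core, drill the following tunnels.

1. A spanning arc in the output annulus of each unchosen feeding diode, and in one annulus of each doubled edge.
2. In each diode, the upper tunnel of the two-bridge link. Its exterior is the exterior of the lower trivial tangle, a handlebody in which the input meridian is primitive. For a token, extend this tunnel along $\omega\times\{\mathrm{pt}\}$.
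3. One tunnel for each door. A thin slab $n(\beta_e)\times S^1$ meets the door in $A\times\{1\}$, where $A$ is a thin neighbourhood of $h$. The slab and $A\times[0,1]$ form a product $A\times[0,2]$. Remove $(A-B)\times[0,2]$, which is a neighbourhood of an arc.

The exterior $V$ is a union of handlebody *blocks*, with the following *input* annuli.

| Block | Inputs |
|---|---|
| signal | its chosen feed |
| gate | its premises |
| drilled diode | its input annulus |
| *pocket*: (region minus the slabs and a neighbourhood of $\Delta\cup\omega$) $\times S^1$ | its source |
| drilled token, together with the part of the core over that neighbourhood | the annulus where it meets a pocket |
| *door pants* $(Y-A)\times[0,1]$ | its two pockets |
| *door ball* $(A\cap B)\times[0,2]$ | none |

Each switch is cut into the blocks $A_c\times[0,1]$ and pants$\,\times[0,1]$. Any one block $A_c\times[0,1]$ may be taken first, with no input. The others follow outward along the chain, with inputs from the preceding block and, for pants, from $u$.

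The inputs of each block are jointly primitive. Apart from the contacts of door balls, all other contacts between blocks are discs. A door ball meets the union of its door pants, its pockets and its signal $\kappa_{k,e}$ in a single disc.

A *schedule* is an ordering of the blocks in which each block follows its inputs, and each door ball follows the blocks it meets. Attaching a handlebody along jointly primitive annuli and some discs amounts to adding collars on those annuli, 0-handles and 1-handles. Hence **if a schedule exists, $V$ is a handlebody**.

Its genus is $n=\dim H_1(G)$. Indeed, $\operatorname{genus}(V)-1$ is $-\chi(M_0)$ plus the number of tunnels. On the other hand, $n-1$ is the sum over vertices of (number of incoming edges $-1$) plus the number of vertex classes listed in §2. The two sums receive equal contributions:

- $f-1$ from a signal with $f$ feeds;
- $m-1$ from a gate and $r-1$ from a switch;
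- $1$ from each diode and from each doubling;
- $16$ from a core together with its eight doors.

**Lemma 4.1.** *Let $N$ be the union of an initial segment of a schedule, and let $\tau$ be a tunnel whose neighbourhood $n(\tau)$ meets only blocks of $N$. Let $\tau'$ be properly isotopic to $\tau$ in $N\cup n(\tau)$, disjoint from the later blocks, and with ends on $\partial M_0$. Then replacing $\tau$ by $\tau'$ gives an isotopic splitting.*

*Proof.* The manifold $V\cup n(\tau)$ is obtained from $N\cup n(\tau)$ by adding collars on annuli, 0-handles and 1-handles. A collar can be absorbed by a homeomorphism supported away from $\tau\cup\tau'$. The ends of an isotopy of arcs can avoid the feet of a 1-handle. So $\tau$ and $\tau'$ are properly isotopic in $V\cup n(\tau)$. Their exteriors, pushed into the interior, are then isotopic in $M_0$. ∎

### Two schedules

In the following lists, gates and diodes other than the tokens are inserted as soon as their inputs are available.

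**Type $c$.** Suppose the pair of positions lies over $p(c)$, and the two signals $\sigma_{k,p_k(c)}$ are wired to the rules (R1) for $c$. Use the order:

> $A_c$; $[c]$; these two $\sigma$'s; their pockets; the tokens; $r_1,r_2$; $u$; the rest of both switches and all $[c']$; the other $\sigma$'s and pockets; the door pants; the $\alpha_{k,e}$; $\alpha$; the $\kappa$'s; the door balls.

**Type $cc'$,** for an edge with label $(k,e)$. Suppose each $\sigma$ is wired to a rule with premises among $[c],[c']$, and $\kappa_{k,e}$ is wired to the rule (R4) for $cc'$. The positions are arbitrary. Use the order:

> $A_c,A_{c'}$; $[c],[c']$; all $\sigma$'s and pockets; $(*)$; the door pants; all $\alpha_{k',e'}$; $\alpha$; $\kappa_{k,e}$ and its door ball; $(**)$; $r_1,r_2$; $u$; the rest.

The tokens may be placed at either $(*)$ or $(**)$.

Lemma 4.1 permits three changes.

- *Rewiring a signal to another feed that precedes it in a schedule.* Stop at the signal. Spanning arcs of the two annuli are isotopic across its solid torus.
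- *Move (a), in type $cc'$.* Place the tokens at $(*)$ and stop there. At that stage only the source annulus is in the way of the end of $\omega$.
- *Move (b) for the door $(k,e)$, in type $cc'$.* Place the tokens at $(**)$ and stop just before them. The token block is absent, so the end of the door tunnel slides freely across its attaching annulus.

For a vertex $(c,x)$ of $\hat K$, let $V(c,x)$ be the splitting given by the arc systems for $x$ and a wiring of type $c$. By rewiring, its isotopy class does not depend on that wiring.

Suppose $(c,x)$ and $(c',x')$ are adjacent. Start with a wiring of both types $c$ and $cc'$. Perform the moves (a) and (b) that take $x$ to $x'$. Then rewire, within type $cc'$, to a wiring that also has type $c'$. This shows that $V(c,x)$ and $V(c',x')$ are isotopic.

Put $V_\gamma=V(c_0,\gamma x_0)$, using one fixed wiring. By (2.1) we have proved **(1)⇒(2)** of Proposition 1.1. The homeomorphisms between arc systems, multiplied by the identity of $S^1$, give the last assertion of the proposition.

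## 5. States

Fix $\gamma$. Let $\Lambda=\pi_1V_\gamma$ and let $\pi:\Lambda\to G$ be the induced epimorphism. As $\Lambda$ is free of rank $n$, **$\pi$ induces an isomorphism on $H_1$**. We will recover $\gamma H$ from $\pi$.

A *state* is a $\Lambda$-tree $S$ with finite quotient, together with an equivariant map $S\to T$ taking edges to edges. A *morphism* of states is an equivariant graph map over $T$. For a vertex $v$ of $S$, put $B_v=\pi(\operatorname{Stab}v)$. Up to conjugacy this is a subgroup of a vertex group of $\mathbb A$. We use the following terms.

- An edge of $S$ is *lit* if its stabilizer has nontrivial image in $G$.
- A signal is *on* if $B_v\ne1$ for some $v$ over it.
- A vertex over a diode is *full* if $B_v=\Theta$. It is *odd* if the $t$-exponent is nonzero on $B_v$, and *even* otherwise.
- A vertex over a door is *open* if $B_v\not\subset\langle h,h'\rangle$.

Being lit, on, full, odd or open is preserved by morphisms.

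A $\Lambda$-invariant family of characters of the groups $B_v$ is *compatible* if the characters at the two ends of each lit edge agree on its involution. By Bass–Serre theory, such a family extends to a character of $\Lambda$. The isomorphism on $H_1$ then gives our main tool.

> **(E)** Every compatible family is the restriction of a character of $G$. In particular, it vanishes on null elements.

When we specify a family, it is zero at all vertices not mentioned, and "at $v$" means on the orbit of $v$.

**Lemma 5.1.** *Let $v$ be a diode vertex that is not full, with $z\in B_v$. Some character of $B_v$ is $1$ on $z$ and $0$ on all lit input edges at $v$.*

*Proof.* Suppose not. Then every character of $B_v$ that vanishes on the lit input edges also vanishes on $z$. By (E), it is the restriction of a character of $\Theta$.

If some input edge is lit, then $v$ is even, because it is not full. A character of $\Theta$ vanishing on $a$ therefore vanishes on $B_v$. By Burnside's basis theorem, the involutions of the lit input edges generate $B_v$. Hence $z\in D_4$, which is false.

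If no input edge is lit, then every character of the proper subgroup $B_v$ comes from $\Theta$. So $B_v$ is cyclic, generated by an element outside the Frattini subgroup. This contradicts Lemma 2.1(a). ∎

**Lemma 5.2.** *In every state the following hold.*

1. *If a signal is on, some diode feeding it has a full vertex.*
2. *Suppose a diode has null input. If the $a$-exponent is nonzero on $B_v$, then an input edge at $v$ is lit. The diode has at most one orbit of odd vertices.*
3. *If $B_v$ contains the output of a gate, for some $v$ over that gate, then all its premises are on.*
4. *If a vertex over the door $(k,e)$ is open, then $\kappa_{k,e}$ is on.*
5. *If $u$ is off, then $[c]$ is on for at most one $c\in I$ and at most one $c\in J$.*

*Proof.* In each case a failure produces a compatible family that contradicts (E).

(1) Put the nontrivial character on all vertices over the signal. Extend it forward as follows: use the corresponding coordinate on gates, the $\kappa$-exponent on a door, and $c_i\mapsto i \bmod 2$ on the switches if the signal is $u$. Put the $a$-exponent on every diode whose input now has value $1$. These characters vanish on $h$, $hh'$ and $z$, so the extension stops there. If no feeding diode has a full vertex, add the characters of Lemma 5.1 on the feeding diodes. The family is compatible and is nonzero on the null involution of the signal.

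(2) If no input edge at $v$ is lit, use the $a$-exponent at $v$ alone. By (E) it agrees on $B_v$ with $0$ or with the $t$-exponent. So the first assertion holds whenever $B_v$ contains a null element of nonzero $a$-exponent, and in particular whenever $B_v$ contains a conjugate of $a$. *We understand the hypothesis of (2) in this sense, and use it only when $B_v$ contains a conjugate of $a$.* For the second assertion, use the $t$-exponent at one odd vertex. All elements of odd $t$-exponent in the diode are homologous, so there cannot be a second orbit.

(3) If a premise is off, use its coordinate on all vertices over the gate, and the $a$-exponent on all vertices over the following diode.

(4) If $\kappa_{k,e}$ is off, use the $\kappa$-exponent at that vertex. All elements of a door group are null.

(5) Suppose $[c]$ and $[c']$ are on, for distinct $c,c'$ in one switch. By (1), both of their diodes have full vertices. Use the $c$-coordinate over the switch and the $a$-exponent over the diode of $c$. This is compatible because no edge from $u$ is lit. It takes different values on the homologous elements $c$ and $c'$. ∎

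By (1)–(3), if the conclusion of a rule is on, then some rule with that conclusion has all its premises on, and an edge from its gate to its diode is lit.

## 6. The barrier lemma

Let $\varepsilon$ be the edge from the gate of (R3), or of (R5), to its diode. A state is

- *ready* if some $B_v$ over that gate contains the output,
- *held* if no edge over $\varepsilon$ is lit, and
- *critical* if it is both ready and held.

We write $\alpha$-ready, $u$-critical and so on to indicate the rule. In a critical state the conclusion of the rule is off.

**Lemma 6.1.**

(a) *Every state that is not ready maps to a critical state. Every ready state receives a morphism from a critical state.*

(b) *A function on critical states that is preserved by morphisms is constant.*

*Proof.* We use two operations on states. A *fold* equivariantly identifies two edges that share a vertex and have the same image in $T$. Adding a *hair* attaches a free orbit of finite paths, each by one endpoint. Hairs do not affect being ready or held.

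*Step 1. If $S$ is not ready, then its quotient by one or two folds, each available in $S$, is held.*

The state $S$ is held. No vertex group at an end of an edge over $\varepsilon$ contains the corresponding involution. At the gate this is the assumption, and at the diode it is Lemma 5.2(2).

The stabilizers of edges over $\varepsilon$ can acquire a new generator $g$ in only two ways:

- one fold identifies $e$ with $ge$; or
- the two folds identify $e$ with $e'$ and with $ge'$, where $e$ and $e'$ lie in different orbits.

In both cases $\pi(g)$ fixes an edge of $T$ over $\varepsilon$, so it is null. In the first case $g$ fixes the common vertex, so $\pi(g)=1$. The same holds in the second case if both folds occur at the same end of $e$. If they occur at opposite ends, then $g$ represents the cycle formed by $e$ and $e'$ in $H_1(S/\Lambda)$. This cycle is nonzero, which is impossible because $g$ is zero in $H_1(\Lambda)=H_1(G)$.

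*Step 2. Proof of (a).*

Let $S\to S'$ be a morphism, with $S'$ ready and $S$ not ready. Readiness is witnessed by a vertex $v'$ and an element $g$ fixing it. After adding a hair to $S$, we may assume $v'$ has a preimage $v$. The path from $v$ to $gv$ maps to a closed path in the tree $S'$. So finitely many folds, compatible with the map to $S'$, identify $v$ with $gv$. By Step 1, the first ready state in this sequence is critical.

For the first assertion, take $S'=T$. For the second, take $S$ to be a *rose*. By this we mean the Cayley tree of a fixed basis $(y_i)$ of $\Lambda$, subdivided and mapped to $T$ by nontrivial edge paths from a vertex $o$ to the vertices $\pi(y_i)o$. Roses are not ready, and every state receives a morphism from a rose.

*Step 3. If $S$ is not ready, all critical states to which it maps have the same value.*

Take two such states. Add to $S$ the hairs needed for both in Step 2, and add matching hairs to the targets. We obtain two sequences of folds from $S$, each ending at a critical state that maps to the corresponding target.

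Let $S_{ij}$ be the quotient of $S$ by the first $i$ folds of one sequence and the first $j$ folds of the other. Neighbours in this rectangular grid differ by at most one fold. The indices of states that are not ready form a downward closed set $Z$. Its outer rim
$$\{(i,j)\notin Z:\ (\max(i-1,0),\max(j-1,0))\in Z\}$$
is connected by horizontal and vertical steps, and contains the ends of both sequences. By Step 1, all states on the rim are critical. So the two values agree.

*Step 4. Proof of (b).*

Step 3 assigns a value to each state that is not ready, and morphisms between such states preserve this value. Any two roses are related by inserting or deleting backtracks and by moving the base vertex along a path. In each such change, one rose maps to the other with a hair added. So all roses have the same value. Every critical state receives a morphism from a rose, which proves (b). ∎

## 7. Counting

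Fix $k$. Let $\Omega\subset\mathbb A$ be the subtree formed by $C_k$ and its sources, doors and sensors. For a state $S$, let $O$ be the set of $e$ such that some vertex over the door $(k,e)$ is open.

### Nets and clusters

Consider the lit edges of $S$ over $\Omega$, omitting those from doors in $O$ to their sensors. At each vertex, sort these edges into *slots*.

- At an even sensor vertex, each edge has an involution $a_i$. There are two slots, according to the parity of $i$.
- At a vertex over a door not in $O$, there are three slots, for the involutions $h$, $h'$ and $hh'$.
- Every other vertex has one slot.

Split each vertex into its nonempty slots. This gives a $\Lambda$-forest. Its components made of edges at the core are called *nets*. Those made of door-to-sensor edges are called *clusters*. Morphisms take nets into nets.

A door vertex is *complete* if it has three nonempty slots. Rejoin the three slots of each complete vertex, obtaining a forest $\tilde{\mathcal G}$ with finite quotient $\mathcal G$. Counting $\Lambda$-orbits, let

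- $\nu_1$ and $\nu_0$ be the numbers of nets with and without a full source,
- $\mu$ be the number of clusters, and
- $q$ be the number of complete vertices.

Let $m$ be the number of components of $\mathcal G$. Let $b$ be the first Betti number of the quotient graph before rejoining.

Let $U\subset H_1(G)$ be spanned by the two classes of $C_k$ and the classes $t$ of its seven sources, so $\dim U=9$. Let $\ell$ be the dimension of the subspace spanned by the groups $B_v$ of the core and source vertices of $\tilde{\mathcal G}$. By Lemma 5.2(2), $\ell$ is at least the number of orbits of full sources in $\tilde{\mathcal G}$. In particular $\ell\ge\nu_1$.

**Lemma 7.1.** *Every cluster contains a complete vertex, and $q\ge\nu_0+\mu$. Moreover*
$$9\ \ge\ b_1(\mathcal G)+\ell\ =\ m+\mu+(\ell-\nu_1)+\nu_0+b+2(q-\nu_0-\mu).\tag{7.1}$$

*Proof.* Assign an unknown in $\mathbb F_2$ to each orbit of clusters and to each orbit of nets without a full source. Assign $0$ to the other nets. At each complete vertex, impose the equation that the three values sum to zero.

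A solution gives a compatible family taking these values on the edge involutions:

- at core vertices and at doors in $O$, use a multiple of the $h$-exponent;
- at odd sensor vertices, use a multiple of the $a$-exponent;
- at sources, use Lemma 5.1;
- at even sensor vertices, use a character of $\langle D_4,t^2\rangle$ that kills $t^2$; it can take any values on $a_0,a_1$, and it kills $z$;
- at the other doors, use a character of $\langle h,h'\rangle\cong(\mathbb Z/2)^2$; the imposed equation is the only constraint.

All these involutions are null, so by (E) the only solution is zero. This proves the first two assertions.

The equality in (7.1) is a rearrangement of $m-b_1(\mathcal G)=\nu_1+\nu_0+\mu-b-2q$.

For the inequality, let $W\subset H_1(G)$ be spanned by the stabilizers of the components of $\tilde{\mathcal G}$. Let $j$ be the number of sensors having an odd vertex in $\tilde{\mathcal G}$. The map $\mathcal G\to S/\Lambda$ is injective on edges, and hence on $H_1$. Since $H_1(G)=H_1(\Lambda)$ maps onto $H_1(S/\Lambda)$, killing the vertex groups, we get
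$$\dim W=b_1(\mathcal G)+\ell+j .$$

Each component stabilizer maps into a conjugate of $\pi_1\Omega$. So $W$ lies in the sum of $U$ and the classes $t$ of the sensors.

Suppose a sensor has no odd vertex in $\tilde{\mathcal G}$. Its $t$-exponent extends to a character of $\pi_1\Omega$, which two-colours the edges of the Bass–Serre tree of $\Omega$. Adjacent edges have different colours only when they meet at that sensor with involutions $a_i$ of different parity. Such edges were separated in forming $\tilde{\mathcal G}$. So each component has one colour, and this $t$-coordinate vanishes on $W$.

The classes $t$ of the other $j$ sensors belong to $W$. Hence
$$b_1(\mathcal G)+\ell=\dim(\text{projection of }W\text{ to }U)\le 9.\tag{7.2}$$
∎

### Coordinates

Let $\theta:G\to F$ restrict to the projection on $C_k$, and kill the other vertex groups and the stable letters. Consider the vertex of $T$ fixed by $C_k$. Its neighbouring sources correspond to the lifted source intervals in $\tilde R$, and so to the vertices of $\tilde\Gamma$. If the source $s$ corresponds to $x$, put $\operatorname{pos}(gs)=\theta(g)x$. If $v_0$ is the neighbouring token vertex corresponding to $\tilde\Delta$, put $\theta(gv_0)=\theta(g)$.

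These functions are well defined on the source and token vertices of $T$. We pull them back to states.

We will use the following observation.

> **(N)** If $b=0$ and $\ell$ equals the number of orbits of full sources in $\tilde{\mathcal G}$, then $\theta\pi$ kills the stabilizer of every net.

Indeed, the core vertex groups in $\tilde{\mathcal G}$ then consist of null elements. If one of them had nontrivial image in $F$, that image would be free and would have a nonzero character. This character vanishes on $h$, so it contradicts (E). The other vertex groups are finite. Since $b=0$, the stabilizer of a net is generated by vertex stabilizers, and (N) follows.

**Lemma 7.2.** *Suppose $O=\emptyset$. Then every net contains a full source, and all full sources in a given net have the same value of $\operatorname{pos}$. If $S$ is also $\alpha$-ready, there is exactly one orbit of complete vertices over each door.*

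*Proof.* First suppose $S$ is $\alpha$-ready. By Lemma 5.2 there is a cluster over each door, so $\mu\ge8$ and $m\ge1$. Then (7.1) forces
$$q=\mu=8,\qquad \nu_0=b=0,\qquad \ell=\nu_1 .$$
So each orbit of nets contains exactly one orbit of full sources, and the claims follow from (N).

Otherwise, Lemma 6.1 gives a morphism to an $\alpha$-critical state $S'$. In $S'$ the signal $\alpha$ is off, so no door is open, and the first case applies. This gives the claim about $\operatorname{pos}$ in $S$. It remains to prove $\nu_0=0$.

Take the orbits of nets and clusters of $S'$ met by the nets and clusters of $S$. Say there are $\nu'$ and $\mu'$ of them. Join their quotients at the complete vertices of these clusters, obtaining a graph $\mathcal K$. Each of these clusters has one complete vertex in the quotient, and it is the image of a complete vertex of $S$. So its two nets are among those taken.

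If $\mathcal K$ has $m'$ components, then $m'\le m$ and $\mu'\le\mu$. By the first case, all the parts of $\mathcal K$ are trees, so $b_1(\mathcal K)=m'+\mu'-\nu'$. Also by the first case, and by Lemma 5.2(2), its core and source groups span a space of dimension $\nu'$.

The equality in (7.2) applies to $\mathcal K$ with the same proof. The space $W$ for $\mathcal G$ is contained in the one for $\mathcal K$. Therefore
$$b_1(\mathcal G)+\ell\le b_1(\mathcal K)+\nu'\le m+\mu .$$
Now (7.1) gives $\nu_0=0$. ∎

## 8. Recovering the coset

### States from a schedule

Let $N$ be an initial segment of the type $c_0$ schedule for $V_\gamma$. Up to homotopy, $V_\gamma$ is $N$ with a graph attached. So $\Lambda$ is the free product of the fundamental groups of the components of $N$ and a free group.

Cut the preimage of $N$ in $\tilde V_\gamma$ along the lifted gluing surfaces. The dual graph is a forest that maps equivariantly to $T$. Joining its components by free orbits of paths, as the attached graph prescribes, gives a state.

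Stopping just after the gate of (R3) gives an $\alpha$-critical state $S_\alpha$. Stopping just after the gate of (R5) gives a $u$-critical state $S_u$.

### The doors cannot move

**Lemma 8.1.** *In every $\alpha$-critical state, the full sources in the two nets at a complete vertex over the door $(k,e)$ have as positions the two ends of a lift of $e$.*

*Proof.* By Lemma 7.2, these nets define an unordered pair of vertices of $\tilde\Gamma$, up to the action of $F$. Morphisms of $\alpha$-critical states preserve complete vertices, nets and full sources, so they preserve this pair. By Lemma 6.1(b), we may compute it in $S_\alpha$. There, a lift of the door pants joins the pockets on the two sides of a lift of $\beta_e$. Their labels are the ends of a lift of $e$. ∎

### The positions of the tokens

Let $S$ be $u$-critical. By Lemma 5.2, the $k$th token has exactly one orbit of full vertices $v$, and each of them lies in a net. Define
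$$\operatorname{Pos}_k(S)=\{\theta(v)^{-1}\operatorname{pos}(s): s\text{ is a full source in the net of }v\}\subset\tilde\Gamma .$$
This does not depend on $v$. Put $\operatorname{Pos}(S)=\operatorname{Pos}_1(S)\times\operatorname{Pos}_2(S)$.

These sets can only grow under morphisms of $u$-critical states. If a point of $\operatorname{Pos}_k(S)$ lies over $w$, then $\sigma_{k,w}$ is on, by Lemma 5.2(2).

**Lemma 8.2.** *The set $\operatorname{Pos}_k(S)$ is either a single vertex or the two ends of a lift of an edge $e$. In the second case, $[c]$ and $[c']$ are on for some edge $cc'$ with label $(k,e)$.*

*Proof.* If $O=\emptyset$, apply Lemma 7.2.

Otherwise let $e\in O$. By Lemma 5.2, all premises $\alpha,[c],[c']$ of some rule (R4) with label $(k,e)$ are on. Since $u$ is off, the edge $cc'$ is unique, so $O=\{e\}$.

As $\alpha$ is on, $S$ is $\alpha$-ready. It therefore receives a morphism from an $\alpha$-critical state. By Lemma 8.1, all seven sources have full vertices in nets of $S$. Since vertices over the door $e$ are no longer split, some net contains full sources positioned at the two ends of a lift of $e$. Thus
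$$\ell\ge7,\qquad \nu_1\le6,\qquad \mu\ge7,\qquad m\ge1 .$$
Now (7.1) forces $\ell=7$, $\nu_1=6$ and $\nu_0=b=0$. So every net contains a full source, and only the orbit of the net just described contains two orbits of full sources. The result follows from (N). ∎

Let $\mathcal I(S)$ be the set of components of $\hat K$ that contain a vertex $(c,x)$ with $[c]$ on and $x\in\operatorname{Pos}(S)$.

**Lemma 8.3.** *If $S\to S'$ is a morphism of $u$-critical states, then $\mathcal I(S)=\mathcal I(S')$.*

*Proof.* The inclusion $\mathcal I(S)\subset\mathcal I(S')$ is immediate. Conversely, let $(c,x)$ witness a component in $\mathcal I(S')$. Choose $y\in\operatorname{Pos}(S)\subset\operatorname{Pos}(S')$.

Suppose $y\ne x$. By Lemmas 8.2 and 5.2(5), $y$ differs from $x$ in one coordinate, along a lift of the label of an edge $cc'$ with $[c']$ on in $S'$. Then $(c',y)$ is adjacent to $(c,x)$. So we may assume $y=x$.

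It remains to show that $[c]$ is on in $S$. Suppose not. By Lemma 5.2(5) applied to $S'$, at most one signal $[c^*]$ is on in $S$, and $c^*$ has the opposite parity to $c$.

Both signals $\sigma_{k,p_k(c)}$ are on in $S$. The rules (R2) and (R6) each have a premise that is off. So both signals are on by (R1) for $c^*$. This gives $p(c^*)=p(c)$, contradicting parity. ∎

*End of the proof of Proposition 1.1.* By Lemmas 8.3 and 6.1(b), the set $\mathcal I(S)$ depends only on $\pi:\Lambda\to G$. It is unchanged when $\pi$ is precomposed with an isomorphism of free groups. Hence it is an invariant of the Nielsen class.

In $S_u$ no door is open and $[c_0]$ is on. Each token is joined through its pocket to a full source, so $\operatorname{Pos}(S_u)=\{\gamma x_0\}$. By parity and Lemma 5.2(5), $\mathcal I(S_u)$ consists of the single component containing $(c_0,\gamma x_0)$. By (2.1), this proves **(3)⇒(1)**. ∎

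## 9. Closing the manifold along a barrier

We use the following result of Bachman [B1, Theorems 6.2, 8.1 and 9.1], published in [B2].

**Theorem (Bachman).** *Let $M_1,M_2$ be compact, orientable, irreducible 3-manifolds with connected, homeomorphic, incompressible boundaries, neither of which is an $I$-bundle. Given $g$, every sufficiently complicated gluing map $\phi$ has the following properties.*

(i) *Every unstabilized splitting of $M_1\cup_\phi M_2$ of genus at most $g$ is an amalgamation of splittings of $M_1$ and $M_2$, and possibly a Type II splitting of $\partial M_1\times I$.*

(ii) *If a splitting of genus at most $g$ is an amalgamation of unstabilized, boundary-unstabilized splittings of $M_1$ and $M_2$, then it determines these two splittings up to isotopy.*

*Proof of Theorem B.* Since $\partial M_0$ is connected, every Heegaard surface of $M_0$ bounds a handlebody whose fundamental group maps onto $G$. So its genus is at least $n$. The splittings $V_\gamma$ therefore have minimal genus, and are neither stabilized nor boundary-stabilized.

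Take $M_1$ and $M_2$ to be copies of $M_0$, and put $g=2n-\operatorname{genus}(\partial M_0)$. Choose $\phi$ by Bachman's theorem. This choice does not depend on $\gamma$. The manifold $M=M_1\cup_\phi M_2$ is closed, orientable and irreducible.

Let $\Sigma_\gamma$ be the amalgamation of $V_\gamma$ in $M_1$ with one fixed genus $n$ splitting of $M_2$. It has genus $g$ and is computable from $\gamma$. By (i), $M$ has no splitting of smaller genus. The homeomorphisms of Proposition 1.1 extend over $M_2$ by the identity, so the $\Sigma_\gamma$ are pairwise homeomorphic.

If $\gamma H=\gamma'H$, then $V_\gamma$ and $V_{\gamma'}$ are isotopic. Hence so are their amalgamations, with sides preserved. Conversely, if the surfaces $\Sigma_\gamma$ and $\Sigma_{\gamma'}$ are isotopic, then (ii) shows that $V_\gamma$ and $V_{\gamma'}$ are isotopic. So $\gamma H=\gamma'H$. ∎

*Proof of Theorems A and C.* Let $\langle y_1,y_2\mid\mathcal R\rangle$ be a finitely presented group with unsolvable word problem. Following Mihailova [Mi], let $H$ be generated by $(y_1,y_1)$, $(y_2,y_2)$ and the elements $(1,r)$ for $r\in\mathcal R$. Then $(1,w)\in H$ exactly when $w$ is trivial in this group.

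By Theorem B, this happens exactly when $\Sigma_{(1,w)}$ is isotopic to $\Sigma_{(1,1)}$. So isotopy is undecidable. The same reduction, with Proposition 1.1(3), proves Theorem C.

Finally, suppose an algorithm enumerated exactly one representative of each isotopy class of irreducible splittings of $M$. The $\Sigma_\gamma$ are irreducible, being minimal genus splittings of an irreducible manifold. A PL isotopy between two surfaces, if one exists, can be found by exhaustive search. We could therefore locate $\Sigma_{(1,w)}$ and $\Sigma_{(1,1)}$ in the list and compare their places. This would decide whether they are isotopic, a contradiction. ∎
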